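\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bs}{\mathbf s}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Mirabolic periods and subconvexity for $\GL_2\times\GL_m$]{Mirabolic periods and the subconvexity problem for $\GL_2\times\GL_m$}
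\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional subconvex bound in the level aspect for Rankin--Selberg $L$-functions on $\GL_2\times\GL_m$, for every $m\geq 3$. The cusp form on $\GL_m$ is fixed and arbitrary. The form on $\GL_2$ is a holomorphic newform whose level is squarefree and suitably factorable, for instance smooth. The proof rests on new parahoric test vectors and on a non-concentration estimate for cusp forms on the mirabolic group.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in S_{2k}(N)$ be a newform on $\Gamma_0(N)$ of fixed weight and squarefree level, and let $\pi$ be the automorphic representation of $\PGL_2(\A)$ that it generates. Fix a unitary cuspidal automorphic representation $\sigma$ of $\GL_m(\A)$. The (finite part of the) Rankin--Selberg $L$-function $L(\pi\otimes\sigma,s)$ is an Euler product of degree $2m$. At a prime where $\pi$ and $\sigma$ are unramified, with Satake matrices $A_p$ and $B_p$, its factor is
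\[
L_p(\pi\otimes\sigma,s)=\det(\mathbf 1_{2m}-A_p\otimes B_p\cdot p^{-s})^{-1}.
\]
The conductor has size $N^m$, so the convex bound for the central value is $N^{m/4+\varepsilon}$. The \emph{subconvexity problem} for the family
\begin{equation}\label{problem}
L(\pi\otimes\sigma,1/2),\qquad \sigma\text{ on }\GL_m\text{ fixed},\quad N\to\infty,
\end{equation}
asks for an exponent smaller than $m/4$.

For $m=1$ this was achieved by Duke, Friedlander and Iwaniec \cite{DFI}, and for $m=2$ by Kowalski, Michel and VanderKam \cite{KMV}; see \cite{MV} for the general form of both results. Venkatesh \cite{V} treated triple products, where $\sigma$ is a tensor product of two forms on $\GL_2$. For $m=3$, Kumar, Munshi and Singh \cite{KMS} obtained subconvexity in a range where both levels grow, and Munshi treated the levels $p^j$ with $j\geq2$ (see the account in \cite[\S1]{Mi}). Pal and de Vera-Piquero \cite{PV}, building on Nelson \cite{N1}, gave a conditional bound for $L(f\otimes\mathrm{Ad}(g),k)$ when $f$ and $g$ have squarefree level and $g$ varies. In arbitrary rank there are the results of Nelson \cite{N2,N3}, Marshall \cite{Mar}, Yang \cite{Y} and Hu--Nelson \cite{HN1,HN2}. At the finite places, these save a power only when the conductor does not drop. This excludes the Steinberg representation, and therefore all squarefree levels in \eqref{problem}.

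Our main result solves \eqref{problem} in every rank when the level is smooth.

\begin{theorem}\label{thm:intro}
For every $m\geq3$ there is $\delta=\delta(m)>0$ with the following property. Let $\sigma$ be a unitary cuspidal automorphic representation of $\GL_m(\A)$, and let $f\in S_{2k}(N)$ be a newform of squarefree level $N$. If no prime factor of $N$ exceeds $N^{1/m^8}$, then
\[
L(\pi\otimes\sigma,1/2)\ll_{k,\sigma}N^{m/4-\delta}.
\]
\end{theorem}

These levels form a positive proportion of the squarefree integers. In fact we only need $N$ to have one divisor of a suitable size (Theorem \ref{thm:main}). The representation $\sigma$ may be ramified, and it need not be self-dual or tempered. For $m\geq4$ we know of no earlier subconvex bound in \eqref{problem} for a general $\sigma$, along any family of squarefree levels. The case $j=2$ of the following corollary concerns the degree $6$ central values of \cite{PV}.

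\begin{corollary}\label{cor:intro}
Let $g$ be a fixed newform of weight at least $2$ without complex multiplication, let $\tau$ be its unitary automorphic representation, and let $j\geq2$. For $f$ as in Theorem \ref{thm:intro} with $m=j+1$, one has
\[
L(\pi\otimes\mathrm{Sym}^j\tau,1/2)\ll_{k,g,j}N^{(j+1)/4-\delta(j+1)}.
\]
\end{corollary}

We do not treat prime $N$, nor the family of \cite{N1,PV} in which $g$ varies and $f$ is fixed.

Here is the idea of the proof. Write $m=2a+1$ or $m=2a+2$. The $a$-th power of the central value is essentially an inner product $\langle\varphi,F\rangle$ on the mirabolic subgroup of $\GL_{2a+1}$. The function $\varphi$ comes from $\sigma$, and $F$ comes from an Eisenstein series in $\pi\boxplus\dots\boxplus\pi$. The Cauchy--Schwarz inequality gives the convex bound. Poisson summation shows that $F$ has thin support, so it is enough to prove that $\varphi$ does not concentrate there. To this end we factor $N=N_1N_2$ and take a vector in $\sigma$ that is spherical at $N_1$ and parahoric at $N_2$. The first choice makes the mirabolic quotient wrap many times around $\GL_m(\Q)\backslash\GL_m(\A)$. The second makes the different sheets nearly orthogonal. For even $m$ the orthogonality comes from $\SL_2(\mathbb F_p)$, and for odd $m$ from counting solutions of a bilinear equation.

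Several ingredients are borrowed. Estimating a period by Cauchy--Schwarz and the geometry of a cycle follows \cite{V,MV,N2}. An Eisenstein series on the smaller group is used to reach a power of an $L$-function in \cite{N3}. Whittaker functions concentrated near the identity appear in \cite{N3,HN2}, and Proposition \ref{prop:vector} is a depth zero substitute for them. Factorable conductors were exploited by Heath-Brown \cite{HB} and Munshi \cite{Mu}, and Lemma \ref{lem:SL2} is the dimension argument of \cite{SX}.

The paper is organized as follows. Sections \ref{sec:notation} and \ref{sec:background} contain notation and background. In Section \ref{sec:strategy} we state the precise theorem and reduce it to two estimates for one period. Section \ref{sec:test} describes the test vector, and Section \ref{sec:local} computes the local periods. The two estimates are proved in Section \ref{sec:global}, and the results stated above are deduced in Section \ref{sec:app}.

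\section{Notation}\label{sec:notation}

Let $\A$ be the adele ring of $\Q$ and $\psi$ the standard character of $\A/\Q$. Put $G_r=\GL_r$. Let $U_r$ be its upper unitriangular subgroup, with the character $\psi(u)=\psi(\sum u_{i,i+1})$, let $K_r\subset G_r(\A)$ be the standard maximal compact subgroup, and let $w_r$ be the antidiagonal permutation matrix. The standard row vectors are $e_1,\dots,e_r$. We embed $G_{r-1}$ in the upper left corner of $G_r$. The \emph{mirabolic group} $P_r$ is the stabilizer of $e_r$. It consists of the matrices
\[
n(b)h=\begin{pmatrix}h&b\\0&1\end{pmatrix},\qquad h\in G_{r-1},
\]
and carries the right Haar measure $db\,dh$. The groups $\Z_p$, $U_r(\Z_p)$ and $G_r(\Z_p)$ have volume $1$. We write $K(p^e)$ for the principal congruence subgroup of $G_r(\Z_p)$, and $K_1(p^e)$ for the subgroup with last row congruent to $e_r$ modulo $p^e$. As usual $[H]=H(\Q)\backslash H(\A)$, a superscript $1$ means $|\det|=1$, and $\|x\|$ is the adelic height of a vector.

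We will use a small parameter $\nu>0$. Implied constants may depend on $k$, $\sigma$ and $\nu$, except that those in exponents and those in Section \ref{sec:local} depend only on $m$. The notation $A\lesssim B$ means $A\ll N^{O(\nu)}B$, and $A\approx B$ means $A\lesssim B\lesssim A$. In particular a product over $p\mid N$ of bounded factors is $\lesssim1$.

\section{Whittaker functions and lattices}\label{sec:background}

\subsection{Local Whittaker models}\label{sec:whittaker}

Let $\tau$ be an irreducible unitary generic representation of $G_r(\Q_v)$, in its $\psi$-Whittaker model. The norm
\[
\|W\|^2=\int_{U_{r-1}\backslash G_{r-1}}|W(h)|^2dh
\]
is $G_r$-invariant \cite{Be,Ba}. Every smooth $\psi$-equivariant function on $G_{r-1}$ with compact support modulo $U_{r-1}$ is the restriction of a unique $W\in\tau$ \cite{BZ,Ja}. We call such a vector \emph{Kirillov-compact}. At a finite place, the Kirillov-compact vectors form a $P_r$-submodule whose derivatives of order less than $r$ vanish \cite{BZ}.

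Put $\widetilde W(g)=W(w_r{}^tg^{-1})$. The map $W\mapsto\overline{\widetilde W}$ is an antilinear involution of $\tau$ that intertwines $g$ with ${}^tg^{-1}$. By uniqueness of the invariant norm, $\|\widetilde W\|=\|W\|$.

At a finite place, the newvector $W^\circ$ with $W^\circ(1)=1$ satisfies
\begin{equation}\label{shintani}
W^\circ(p^\lambda)=\delta_r^{1/2}(p^\lambda)s_\lambda(\beta)\qquad(\lambda_1\geq\dots\geq\lambda_r=0),
\end{equation}
where $\delta_r$ is the modular character, $s_\lambda$ is the Schur polynomial, and $\beta$ lists the inverse roots of $L(\tau,s)$, padded with zeros \cite{Mat}. For unramified $\tau$ the condition $\lambda_r=0$ is unnecessary. We also use the local Rankin--Selberg theory of \cite{JPSS}: a zeta integral divided by the $L$-factor lies in $\C[p^{\pm s}]$ and satisfies the local functional equation. By \cite{LRS}, the Satake parameters of $\sigma$ and their inverses have modulus at most $p^{1/2-\vartheta}$, where $\vartheta=1/(m^2+1)$. By Deligne's theorem, $\pi$ is tempered.

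\subsection{Eisenstein series}\label{sec:eis}

Fix a non-empty finite set $S$ of primes, containing those at which $\sigma$ ramifies and all primes below a sufficiently large bound depending on $m$. Put $S_N=S\cup\{p\mid N\}\cup\{\infty\}$. If a global Whittaker function $W$ is spherical outside $S_N$, we define $\|W\|$ by the integral above, taken over the places in $S_N$.

Let $a=\lfloor(m-1)/2\rfloor$. Let $\mathcal B$ be the box of purely imaginary $\bs=(s_1,\dots,s_a)$ with $2j\leq N^{3\nu}\mathrm{Im}(s_j)\leq2j+1$, equipped with the probability measure $d\bs$. For a subtuple $\bs$ of a point of $\pm\mathcal B$, of length $l$, put $\Pi_\bs=\boxplus_j\pi|\cdot|^{s_j}$. Each $W\in\Pi_\bs$ is the Whittaker function of an Eisenstein series $E(\mathfrak f)$. If $W$ is spherical outside $S_N$, then the norm of $\mathfrak f$ in the induced representation satisfies
\begin{equation}\label{eisnorm}
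\|\mathfrak f\|^2\approx L^{S_N}(\mathrm{ad}\,\pi,1)^l\prod_{i<j}|L^{S_N}(\pi\otimes\pi,1+s_i-s_j)|^2\,\|W\|^2\approx\|W\|^2.
\end{equation}
The first relation combines the Rankin--Selberg formula for the Petersson norm, Shahidi's formula for the Whittaker coefficient \cite{Sh}, and the unitarity of the Jacquet integral \cite[Appendix A]{FLO}. The second follows from $L(\mathrm{ad}\,\pi,1)=N^{o(1)}$ \cite{HL}, the convex bound for the derivative of this $L$-function, and $|s_i-s_j|\asymp N^{-3\nu}$.

\subsection{Lattices}

A compact open subgroup $\hat L$ of finite adelic row vectors and an element $g\in G_r(\A)$ define a Euclidean lattice
\[
L(g)=\{x\in\Q^r: xg_{\mathrm{fin}}\in\hat L\},
\]
with length $|xg_\infty|$ and covolume $|\det g|/\vol\hat L$. For column vectors we use $g^{-1}y$ in place of $xg$. A \emph{normalized} length or covolume is one computed after rescaling the lattice to covolume $1$. Let $\lambda(L(g))$ be the normalized length of a shortest non-zero vector.

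Call a Whittaker function $W$ in $\sigma$, $\tilde\sigma$ or $\Pi_\bs$ \emph{admissible} if it is spherical outside $S_N$, is fixed by $K(p^e)$ with $e$ bounded at each prime $p\in S_N$ (in terms of $m$ alone if $p\notin S$), and has each archimedean Sobolev norm $\ll\|W\|$. The last condition is automatic for a fixed finite set of archimedean $K$-types.

\begin{lemma}\label{lem:RS}
If $W$ is admissible on $G_r(\A)$ and $0<t\ll1$, then
\[
\int_{\Q^\times U_r(\A)\backslash G_r(\A)^1}|W(g)|^2\,\mathbf 1(\|e_rg\|\leq t)\,dg\lesssim t^r\|W\|^2.
\]
\end{lemma}

\begin{proof}
Write $g=zhk$ with $z$ central, $h\in G_{r-1}(\A)$ and $k\in K_r$. The measure involves the factor $|\det h|^{-1}=\|e_rg\|^r$, so the integral is
\[
\ll t^{r(1+\nu)}\int_{K_r}\int_{U_{r-1}(\A)\backslash G_{r-1}(\A)}|W(hk)|^2|\det h|^\nu\,dh\,dk.
\]
By \eqref{shintani}, the primes outside $S_N$ contribute at most a Rankin--Selberg $L$-value at $1+\nu$, which is $\ll1$. At a prime in $S_N$, invariance under $K(p^e)$ forces $|\det h|_p\leq p^{O(e)}$. At infinity, the action of the Lie algebra of $U_r$ bounds the integral weighted by $|\det h|_\infty^\nu$ by a Sobolev norm. We conclude by invariance of the norm.
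\end{proof}

\begin{corollary}\label{cor:tail}
Let $\phi'\in\sigma$ have admissible Whittaker function $W'$. Let $\hat L$ be obtained from $\hat\Z^m$ (rows or columns) by scaling the coordinates at each $p\mid N$ by bounded powers of $p$. Then $\int_{[G_m]^1}|\phi'|^2\lesssim\|W'\|^2$, and for $t\ll1$
\[
\int_{[G_m]^1}|\phi'(g)|^2\,\mathbf 1(\lambda(L(g))\leq t)\,dg\lesssim t^m\|W'\|^2.
\]
\end{corollary}

\begin{proof}
After a translation, and $g\mapsto{}^tg^{-1}$ if needed, $\hat L$ is $\hat\Z^m$ as a set of rows. Bound the indicator by the number of rational lines of height at most $t$, unfold, and apply Lemma \ref{lem:RS}. By Minkowski's theorem the indicator is identically $1$ when $t$ is a large constant.
\end{proof}

\section{Mirabolic periods and a subconvex bound}\label{sec:strategy}

Put $\theta=1/(m+1)$ if $m$ is odd, and $\theta=2/m$ if $m$ is even.

\begin{theorem}\label{thm:main}
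For each $m\geq3$ there is $c_m>0$ such that the following holds. Let $0<\eta\leq m^{-7}$, and suppose that the squarefree level $N$ of $f$ has a divisor $D$ with $N^{\theta+\eta}\leq D\leq N^{\theta+m^{-7}}$. Then, for every unitary cuspidal $\sigma$ on $\GL_m(\A)$,
\[
L(\pi\otimes\sigma,1/2)\ll_{k,\sigma,\eta}N^{m/4-c_m\eta}.
\]
\end{theorem}

We take $\nu=c_m\eta$ with $c_m$ small, let $N$ be large, and suppose for a contradiction that
\begin{equation}\label{large}
|L(\pi\otimes\sigma,1/2)|\geq N^{m/4-\nu}.
\end{equation}
Put $d=2a$ and $c=m-d\in\{1,2\}$. Let $N_1$ and $N_2$ be the parts of $D$ and $N/D$ prime to $S$, and define $\Delta$ by
\[
\Delta^2=N_1^aN_2^{-a/m}\quad(m\text{ odd}),\qquad \Delta^2=N_1^aN_2^{-1}\quad(m\text{ even}).
\]
The hypothesis on $D$ gives $N^{\eta/2}\ll\Delta\ll N^{1/(4m^6)}$ and $N_2\gg N^{2/5}$. Hence
\begin{equation}\label{Delta}
\Delta\gg N^{\eta/2},\qquad \Delta^{10m^4}\leq N_2.
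\end{equation}

For $\phi'\in\sigma$ with Whittaker function $W'$, put
\[
\phi'_\psi(g)=\sum_{\gamma\in U_d(\Q)\backslash G_d(\Q)}W'(\gamma g),\qquad \varphi=|\det|^{(1-c)/2}\,\phi'_\psi\big|_{P_{d+1}(\A)}.
\]
By the Fourier expansion of cusp forms, $\phi'_\psi=\phi'$ if $m$ is odd. If $m$ is even, then $\phi'_\psi(g)=\int_{(\Q\backslash\A)^{m-1}}\phi'(n(b)g)\psi(-b_{m-1})db$.

Fix a smooth $\varrho\geq0$ supported in $[1,2]$ with $\int\varrho(t)d^\times t=1$. Given $Z>0$ and a $\psi$-equivariant function $\cW$ on $G_d(\A)$, define a function on $[P_{d+1}]$ by
\[
F(n(b)h)=\varrho(|\det h|/Z)\sum_{\gamma\in U_d(\Q)\backslash G_d(\Q)}\psi(e_d\gamma b)\cW(\gamma h).
\]
Summation over $U_d(\Q)\backslash G_d(\Q)$ is an isometry into $L^2([P_{d+1}])$, by $d$ applications of Parseval's identity. Thus the \emph{mirabolic period} unfolds:
\begin{equation}\label{period}
\cP_Z:=\int_{[P_{d+1}]}\varphi\overline F=\int_{U_d(\A)\backslash G_d(\A)}W'(h)\overline{\cW(h)}\,|\det h|^{(1-c)/2}\varrho(|\det h|/Z)\,dh.
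\end{equation}
In Section \ref{sec:test} we choose $W'$ and $\cW$ and define volumes $V_r$. For these choices we prove the following two statements.

\begin{proposition}\label{prop:lower}
Under \eqref{large}, there is $Z\approx N^{-am/2}$ with $|\cP_Z|^2\gtrsim V_d^2/Z$.
\end{proposition}

\begin{proposition}\label{prop:upper}
If $Z\approx N^{-am/2}$, then $|\cP_Z|^2\lesssim\Delta^{-1/(8m)}V_d^2/Z$.
\end{proposition}

By \eqref{Delta} these are incompatible when $c_m$ is small, and Theorem \ref{thm:main} follows.

\section{Choice of the test vector}\label{sec:test}

We describe place by place a vector $W'=\otimes W'_v\in\sigma$, vectors $W_\bs=\otimes W_v\in\Pi_\bs$ for $\bs\in\mathcal B$, and a Schwartz function $\Phi=\otimes\Phi_v$ on $\A^d$. Let $\mathcal R$ be a set of representatives for $\prod_{p\mid N_1}G_d(\Z_p)/K_1(p^a)$. We then put
\[
\cW_\bs(h)=\sum_{k\in\mathcal R}W_\bs(hk)\Phi(e_dhk),\qquad \cW=\int_{\mathcal B}\omega(\bs)\cW_\bs\,d\bs,
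\]
where the phases $\omega(\bs)$ are fixed in Section \ref{sec:lower}. We write $\cW_\bs=\otimes\cW_v$, and
\[
\cI_v(s)=\int_{U_d(\Q_v)\backslash G_d(\Q_v)}W'_v(h)\overline{\cW_v(h)}\,|\det h|^{s-c/2}dh
\]
for the local periods.

\subsection{Primes outside $S$ not dividing $N_2$}

Here $W'_p$ and $W_p$ are the normalized newvectors. We let $\Phi_p$ be the characteristic function of $\Z_p^d$ if $p\nmid N_1$, and of $e_d+p^a\Z_p^d$ if $p\mid N_1$. In the second case $\Pi_{\bs,p}$ has conductor $p^a$. The function $\cW_p$ is then spherical, and $\cW_p(p^\lambda)$ equals $W_p(p^\lambda)$ if $\lambda_d=0$ and vanishes otherwise.

\subsection{Primes dividing $N_2$}

For a row vector $x\in\Q_p^r$ put $\kappa(x)=\min_j(2\val(x_j)+j)$. Let $J_r$ be the unit group of the order
\[
\{g:\kappa(xg)\geq\kappa(x)\text{ for all }x\}=\{g: 2\val(g_{ij})\geq i-j\}.
\]
It is a parahoric subgroup with blocks of sizes $\lceil r/2\rceil$ and $\lfloor r/2\rfloor$. It contains $J_{r-1}$, it is stable under $g\mapsto w_r{}^tg^{-1}w_r$, and $\psi$ is trivial on $U_r\cap J_r$. Let $\Phi^{(r)}$ be the characteristic function of $\{\kappa\geq r\}$, a set of volume $p^{-\lfloor r^2/4\rfloor}$. Put
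\[
\mu_r=\vol(U_r\backslash U_rJ_r),\qquad V_r=\prod_{p\mid N_2}\mu_r.
\]
Since $\vol J_r\asymp p^{-\lfloor r^2/4\rfloor}$ and $\vol\{b:n(b)\in J_r\}=p^{\lfloor(r-1)^2/4\rfloor}$, we have
\begin{equation}\label{volumes}
V_r\approx N_2^{-\lfloor r^2/4\rfloor}V_{r-1}.
\end{equation}

Let $\St(z)$ be the Steinberg representation of $G_2(\Q_p)$ twisted by the unramified character $p\mapsto z$. Put $l=\lfloor r/2\rfloor$. For a tuple $z$ of complex numbers of modulus $1$, let $\tau_z$ be the representation $\St(z_1)\boxplus\dots\boxplus\St(z_l)$ of $G_r$, with one further unramified character $p\mapsto z_0$ if $r$ is odd. The Steinberg representation has a line of Iwahori-fixed vectors and no spherical vector. Mackey theory therefore shows that $\tau_z^{J_r}$ is a line. It also shows that, for even $r$, a parahoric with blocks $(j,r-j)$ fixes a non-zero vector of $\tau_z$ only if $j=r/2$. Let $W_z\in\tau_z^{J_r}$ be normalized by $W_z(1)=1$, which is possible by Lemma \ref{lem:new} below.

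The representation $\Pi_{\bs,p}$ is of the form $\tau_z$. We take $W_p=W_z$ and $\Phi_p=\Phi^{(d)}$. Let $\xi\in\sigma_p$ be the Kirillov-compact vector whose restriction to $G_{m-1}$ is supported on $U_{m-1}J_{m-1}$ and equals $1$ on $J_{m-1}$. We let $W'_p$ be the orthogonal projection of $\xi$ to $\sigma_p^{J_m}$. Thus $\|W'_p\|^2\leq\|\xi\|^2=\mu_{m-1}$.

\subsection{Primes in $S$}

Let $W_p$ be the Kirillov-compact vector whose restriction to $G_{d-1}$ is supported on $U_{d-1}G_{d-1}(\Z_p)$ and equals $1$ on $G_{d-1}(\Z_p)$. Define $W'_p$ in the same way. By \eqref{shintani}, $W_p$ is obtained from the newvector by a spherical Hecke operator of $G_{d-1}$ whose Satake transform is an inverse $L$-factor. This is a polynomial of bounded degree, so $W_p$ is fixed by $K(p^e)$ for some $e\geq1$ independent of $f$ and $\bs$. Let $\Phi_p$ be the characteristic function of $e_d+p^e\Z_p^d$. Then $\cW_p$ is supported on $U_dK_1(p^e)$, and $\cI_p(s)=\vol K_1(p^e)$.

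\subsection{The archimedean place}

Let $W_\infty$ be the Jacquet integral of a fixed $K$-finite flat section, chosen so that $W_\infty(1)\neq0$ at $\bs=0$. Fix $\Phi_\infty$ with $\Phi_\infty(e_d)\neq0$ and with Fourier transform supported in the unit ball. Fix a Kirillov-compact $W'_\infty$ such that $\cI_\infty(1/2)\neq0$ at $\bs=0$. Then $\cI_\infty$ is entire and bounded in vertical strips, and $|\cI_\infty(1/2)|\gg1$, uniformly for $\bs\in\mathcal B$.

\section{Computation of local periods}\label{sec:local}

At a prime $p\notin S$ not dividing $N_2$, formula \eqref{shintani} and Cauchy's identity give
\begin{equation}\label{unram}
\cI_p(s)=L(\sigma_p\otimes\tilde\Pi_{\bs,p},s).
\end{equation}
For $p\mid N_1$ the restriction $\lambda_d=0$ loses nothing, because $L(\Pi_{\bs,p},s)$ has degree $a<d$. In the rest of this section $p\mid N_2$, and all groups are taken over $\Q_p$.

\subsection{Parahoric Whittaker functions}

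\begin{lemma}\label{lem:support}
Let $W$ be a $\psi^{\pm1}$-equivariant, right $J_r$-invariant function on $G_r$, and let $W(h)\neq0$.
\begin{itemize}
\item[i)] If $\kappa(e_rh)\geq r-t$, then $\val(\det h)\geq-rt/2$. If $t=0$ and equality holds, then $h\in U_rJ_r$.
\item[ii)] If $h\in G_{r'}$ with $r'<r$, then $\kappa(e_{r'}h)\geq r'$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Iwasawa and Bruhat decompositions we may assume that $h$ is monomial. Put $\kappa_i=\kappa(e_ih)$. The matrix $1+xE_{i,i+1}$ lies in $hJ_rh^{-1}$ exactly when $2\val(x)\geq\kappa_i-\kappa_{i+1}$. Since $\psi(x)=1$ for all such $x$, we get $\kappa_i-i\geq\kappa_{i+1}-(i+1)$. Both claims follow, using $2\val(\det h)=\sum_i(\kappa_i-i)$.
\end{proof}

For such $W$ and real $s$, integration over the subset $P_rJ_r$ gives
\begin{equation}\label{descent}
\int_{U_{r-1}\backslash G_{r-1}}|W|^2|\det|^{s-1}\leq\frac{\mu_{r-1}}{\mu_r}\int_{U_r\backslash G_r}|W(h)|^2\Phi^{(r)}(e_rh)|\det h|^sdh.
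\end{equation}

\begin{lemma}\label{lem:new}
A non-zero vector of $\tau_z^{J_r}$ does not vanish at $1$, and for $\mathrm{Re}(s)>0$
\[
\int_{U_r\backslash G_r}W_z(h)\overline{W_{z'}(h)}\,\Phi^{(r)}(e_rh)|\det h|^sdh=\mu_rL(\tau_z\otimes\tilde\tau_{z'},s).
\]
In particular $\|W_z\|^2\ll\mu_{r-1}$.
\end{lemma}

\begin{proof}
Start with arbitrary generators $W_z$, $W_{z'}$. By Lemma \ref{lem:support} the integral is a power series in $p^{-s}$ with constant term $\mu_rW_z(1)\overline{W_{z'}(1)}$. In the dual integral of the functional equation, substitute $hw_r$ for $h$. The Whittaker functions become $J_r$-invariant, and the Fourier transform of $\Phi^{(r)}$ imposes $\kappa(e_rh)\geq0$. So $\val(\det h)\geq-n$, where $n=\lfloor r^2/2\rfloor$, and the dual integral lies in $p^{-ns}\C[[p^s]]$.

The conductor exponents of $\St\otimes\St$ and $\St$ are $2$ and $1$, so that of $\tau_z\otimes\tilde\tau_{z'}$ is exactly $n$. The quotient of the integral by the $L$-factor therefore lies in both $\C[p^{-s}]$ and $\C[p^s]$, and is constant. For $z=z'$ and real $s$ the integral is positive, so $W_z(1)\neq0$. The last claim follows from \eqref{descent} with $s=1$.
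\end{proof}

The Jacquet integral shows that $W_z(h)$ is continuous in $z$. Let $dz$ be the Weyl probability measure of $\mathrm U(l)$ in $z_1,\dots,z_l$, times the uniform measure in $z_0$. For $\lambda=(n,n_0)\in\Z^2$ put $z^\lambda=(z_1\cdots z_l)^nz_0^{n_0}$, omitting $z_0$ if $r$ is even, and define
\[
H_\lambda(h)=\int W_z(h)\,z^{-\lambda}\,dz.
\]
Since $W_{\zeta z}(h)=\zeta^{\val(\det h)}W_z(h)$, this function is supported where $\val(\det h)=\deg z^\lambda$.

\begin{lemma}\label{lem:packet}
If $n,n_0\geq0$, then $\int_{U_r\backslash G_r}|H_\lambda|^2=\mu_r(1+O(p^{-1/2}))$. The region $\kappa(e_rh)<r$ contributes $O(\mu_rp^{-1/2})$ to this integral.
\end{lemma}

\begin{proof}
With $t=p^{-s}$ we have
\[
L(\tau_z\otimes\tilde\tau_{z'},s)=(1-z_0\bar z'_0t)^{-1}\prod_{1\leq i,j\leq l}(1-z_i\bar z'_jt)^{-1}\cdot(1+\mathsf R).
\]
Here $\mathsf R$ is a power series in $z,\bar z',t$, and the absolute values of its coefficients have sum $O(p^{-1/2})$. Integrate the identity of Lemma \ref{lem:new} against $z^{-\lambda}z'^{\lambda}dz\,dz'$ and cancel the power of $t$. By Cauchy's identity and the orthonormality of Schur functions, the term $1$ contributes $\mu_r$. The term $\mathsf R$ contributes $O(\mu_rp^{-1/2})$ uniformly in $\lambda$: the double product times the two Vandermonde determinants is a Cauchy determinant, whose coefficients are bounded. So the integral of $|H_\lambda|^2$ over $\kappa(e_rh)\geq r$ is $\mu_r(1+O(p^{-1/2}))$.

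The central character gives $H_\lambda(p^{-j}h)=H_{\lambda+j(2,1)}(h)$. Hence the same estimate holds over $\kappa(e_rh)\geq r-2j$, uniformly in $j\geq0$. Let $j\to\infty$.
\end{proof}

\subsection{The local period at primes $p\mid N_2$}

The main local fact is that $\xi$ is almost invariant under $J_m$.

\begin{proposition}\label{prop:vector}
We have $\|W'_p-\xi\|\ll p^{-\vartheta/2}\|\xi\|$.
\end{proposition}

\begin{proof}
Put $r=m-1$, and let $W^*(h)=\widetilde W(hw_r)$ for $W\in\sigma_p$ and $h\in G_r$. By Section \ref{sec:whittaker}, $W\mapsto W^*$ is an isometry into $L^2(U_r\backslash G_r,\bar\psi)$. The function $\overline{W_z(w_r{}^th^{-1}w_r)}$ lies in $\tau_z^{J_r}$ and has value $1$ at the identity, so it is $W_z$. The functional equation for $G_m\times G_{m-1}$ therefore reads
\[
\int_{U_r\backslash G_r}\xi^*W_z=\mu_r\,\gamma(\sigma_p\otimes\tilde\tau_z,1/2,\psi)=\mu_r\,\epsilon\,z^{(-m,0)}(1+O(p^{-\vartheta})),
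\]
where $\epsilon$ has modulus $1$ and does not depend on $z$. With $H=H_{(-m,0)}$ we obtain
\begin{equation}\label{correlation}
\Big|\int_{U_r\backslash G_r}\xi^*H\Big|=\mu_r(1+O(p^{-\vartheta})).
\end{equation}

If $m$ is even, then $H(p^{-m/2}h)=H_{(0,m/2)}(h)$. If $m$ is odd, let $\varpi\in G_r$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. It raises $\kappa$ by $1$, normalizes $J_r$, and has square $p$. So it acts on $W_z$ by $\pm z_1\cdots z_l$, with a sign that is constant by continuity, and $H(h\varpi^{-m})=\pm H_{(0,0)}(h)$. In both cases $H$ satisfies the conclusions of Lemma \ref{lem:packet} with the region $\kappa(e_rh)<r$ replaced by $\kappa(e_rh)<r-m=-1$. Since $\|\xi^*\|^2=\mu_r$, we deduce from \eqref{correlation} and Cauchy--Schwarz that
\[
\int_{\kappa(e_rh)<-1}|\xi^*(h)|^2dh\ll\mu_rp^{-\vartheta}.
\]

A matrix $\bar n=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$, with $x\in\Q_p^r$, multiplies $W^*(h)$ by $\psi(\sum_j(e_rh)_jx_{m-j})$. If $\bar n\in J_m$, then $2\val(x_{m-j})\geq j$, and this factor is $1$ whenever $\kappa(e_rh)\geq-1$. Hence $\|\bar n\xi-\xi\|\ll p^{-\vartheta/2}\|\xi\|$.

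Similarly $n(b)\in J_m$ multiplies $\xi(h)$ by $\psi(e_rhb)$, which is $1$ on the support of $\xi$. So $\xi$ is fixed by the group $J'=\Z_p^\times(P_m\cap J_m)$. Every $k\in J_m$ lies in $J'\bar nJ'$ for some such $\bar n$. Indeed $\kappa(e_mk)=m$, so at most one column operation from $J'$ makes the last entry of $k$ a unit, and then $k\in J'\bar n$. Thus $\|k\xi-\xi\|\ll p^{-\vartheta/2}\|\xi\|$ for all $k\in J_m$. Average over $k$.
\end{proof}

\begin{proposition}\label{prop:local}
We have $\cI_p(s)=\mu_d\,L(\sigma_p\otimes\tilde\Pi_{\bs,p},s)\,(1+\mathsf P_p(p^{1/2-s}))$, where $\mathsf P_p$ is a polynomial of degree $O(1)$ with coefficients $O(p^{-\vartheta/2})$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:support}, $\Phi_p(e_dh)=1$ on the support of $W'_p|_{G_d}$. So $\cI_p$ is a zeta integral for $G_m\times G_d$, and it is a power series in $p^{-s}$. As $W'_p$ is fixed by $K(p^{O(1)})$, the dual integral is supported on $\val(\det h)\geq-O(1)$. The quotient of $\cI_p$ by the $L$-factor is therefore a polynomial in $p^{1/2-s}$ of bounded degree.

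Now write $W'_p=\xi+(W'_p-\xi)$. The first term contributes $\mu_d$. By Proposition \ref{prop:vector}, and \eqref{descent} if $c=2$,
\[
\int_{U_d\backslash G_d}|W'_p-\xi|^2|\det|^{1-c}\ll\mu_dp^{-\vartheta}.
\]
By Lemma \ref{lem:new}, the integral of $|\cW_p|^2$ over $\val(\det h)=j$ is $O_j(\mu_d)$. So the second term contributes $O_j(\mu_dp^{-\vartheta/2})$ to the coefficient of $p^{j(1/2-s)}$. Finally, the non-constant coefficients of the inverse $L$-factor, as a polynomial in $p^{1/2-s}$, are $O(p^{-1/2})$.
\end{proof}

We record that $W'$ and $W_\bs$ are admissible. By \eqref{shintani}, Lemma \ref{lem:new} and the temperedness of $\pi$,
\begin{equation}\label{norms}
\|W'\|^2\lesssim V_{m-1},\qquad\|W_\bs\|^2\lesssim V_{d-1},\qquad\int_{U_d(\A)\backslash G_d(\A)}|\cW_\bs|^2|\det|^{1+\nu}\lesssim V_d.
\end{equation}

\section{Global computations and proof of Theorem \ref{thm:main}}\label{sec:global}

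\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

By \eqref{unram} and Proposition \ref{prop:local},
\[
\cI(s,\bs):=\prod_v\cI_v(s)=V_d\,\mathsf e(s,\bs)\prod_{j=1}^aL(\pi\otimes\sigma,s-s_j).
\]
Here $\mathsf e$ is entire, and $\mathsf e\lesssim1$ on a strip $|\mathrm{Re}(s)-1/2|\leq\varepsilon_0$, with $\varepsilon_0>0$ depending only on $m$. Also $|\mathsf e(1/2,\bs)|\gtrsim1$. Indeed the primes dividing $N_2$ are large, and the $L$-factors at $p\in S$ are bounded on the critical line because $\pi_p$ is tempered and $\sigma_p$ is a fixed unitary generic representation.

The convex bound for the derivative and \eqref{large} give $|L(\pi\otimes\sigma,1/2-s_j)|\gg N^{m/4-\nu}$. Choose $\omega(\bs)$ to be the phase of $\cI(1/2,\bs)$. Then $\cI(s)=\int_{\mathcal B}\overline{\omega(\bs)}\cI(s,\bs)d\bs$ satisfies $\cI(1/2)\gtrsim V_dN^{am/4}$.

By \eqref{period} and Mellin inversion,
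\[
\cP_Z=\frac1{2\pi i}\int\cI(1/2+u)\,\tilde\varrho(u)Z^{-u}du,\qquad\tilde\varrho(u)=\int\varrho(t)t^{-u}d^\times t.
\]
The integrand is entire, since $m\neq2$. Moving to $\mathrm{Re}(u)=\pm\varepsilon_0$ and applying the convex bound, we get
\[
\cP_Z\lesssim V_dN^{am/4}\min_\pm\,(ZN^{am/2})^{\pm\varepsilon_0}.
\]
As $\int_0^\infty\cP_Z\,d^\times Z=\cI(1/2)$, some $Z\approx N^{-am/2}$ has $|\cP_Z|\gtrsim V_dN^{am/4}$. \qed

\subsection{The norm and the support of $F$}

From now on $Z\approx N^{-am/2}$. By \eqref{norms} and the isometry of Section \ref{sec:strategy},
\begin{equation}\label{Fnorm}
\|F\|^2\lesssim V_d/Z.
\end{equation}
Let $\phi_\bs$ be the Eisenstein series on $G_d(\A)$ with Whittaker function $W_\bs$, and put $\phi=\int_{\mathcal B}\omega(\bs)\phi_\bs\,d\bs$.

\begin{lemma}\label{lem:poisson}
With $\hat\Phi(y)=\int\Phi(x)\psi(xy)dx$, we have
\[
F(n(b)h)=\frac{\varrho(|\det h|/Z)}{|\det h|}\sum_{\ell\in\Q^d}\ \sum_{k\in\mathcal R}\phi(hk)\,\hat\Phi\big(k^{-1}h^{-1}(b+\ell)\big).
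\]
\end{lemma}

\begin{proof}
Suppose $\Phi(e_dh)\neq0$, and let $p\in S$. Then $h_p\in P_d(\Q_p)K(p^e)$, so the translate of $W_p$ by $h_p$ is Kirillov-compact. Each degenerate term in the Fourier expansion of $\phi_\bs$ along $P_d$ factors through a derivative of order less than $d$ at $p$, and so vanishes at $h$. Thus $\phi_\bs(h)=\sum_{\gamma\in U_d(\Q)\backslash P_d(\Q)}W_\bs(\gamma h)$. Since $\Phi(0)=0$, the sum defining $F$ becomes $\sum_k\phi(hk)\sum_{x\in\Q^d}\Phi(xhk)\psi(xb)$. Apply Poisson summation.
\end{proof}

For $g\in G_m(\A)$ we define a row lattice $\cX(g)$ and a column lattice $\cY(g)$. The local conditions are $\Z_p^m$ for $p\nmid N_2$, and
\[
\hat\cX_p=\{x:2\val(x_j)\geq m-j\},\qquad\hat\cY_p=\{y:2\val(y_j)\geq j-d-1\}\qquad(p\mid N_2).
\]
Both are stable under $J_m$. Put $Q=N_1^a\prod_{p\in S}p^e$, which is prime to $N_2$. For a non-zero term in Lemma \ref{lem:poisson}, consider the vector $y=Q\binom{-\ell}{1}$, with a zero appended if $m$ is even. The support of $\hat\Phi$ shows that $F$ vanishes outside the set
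\[
\cS=\{g\in[P_{d+1}]: Z\leq|\det g|\leq2Z,\text{ and some }y\in\cY(g)\cap\Q^{d+1}\text{ has }y_{d+1}=Q,\ |g_\infty^{-1}y|\leq2Q\}.
\]

\subsection{Passage to $\GL_m$}

Let $R\subset G_m$ be generated by $P_{d+1}$ and $U_m$, so that $R=P_m$ for odd $m$. We identify subsets of $[P_{d+1}]$ with their preimages in $R(\A)$. Let $\Omega_{\mathrm{fin}}$ be the product of $J_m$ at $p\mid N_2$, of a fixed principal congruence subgroup fixing $W'_p$ at $p\in S$, and of $G_m(\Z_p)$ elsewhere.

By the Dixmier--Malliavin theorem, $\phi'$ is a finite sum of convolutions of cusp forms $\phi'_i$ with fixed functions in $C_c^\infty(G_m(\R))$. The $\phi'_i$ differ from $\phi'$ only in their fixed archimedean component. Hence there is a compact set $\Omega=\Omega_\infty\Omega_{\mathrm{fin}}$, with $\Omega_\infty$ fixed, such that
\[
|\phi'_\psi(g)|^2\ll\vol(\Omega_{\mathrm{fin}})^{-1}\sum_i\int_\Omega|\phi'_{i,\psi}(gg')|^2dg'.
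\]
Left Haar measure on $R$ is $|\det|^{-c}$ times right Haar measure, and $\vol(R\cap J_m)/\vol(J_m)=\mu_d/\mu_m$. So, for any $\cS'\subset\cS$,
\begin{equation}\label{thicken}
\int_{\cS'}|\varphi|^2\ll\frac{ZV_d}{V_m}\sum_iM_i(\cS'),\qquad M_i(\cS'):=\int_{R(\Q)\backslash\cS'\Omega}|\phi'_{i,\psi}|^2.
\end{equation}
Using \eqref{volumes} and the definition of $\Delta$, we find
\begin{equation}\label{constant}
ZV_d/V_m\approx\Delta^{-m}V_d/V_{m-1}.
\end{equation}
Below we fix $i$ and drop it from the notation. Integrals over $[G_m]$ are restricted to $|\det g|\asymp Z$.

Call non-zero vectors $x\in\cX(g)$ and $y\in\cY(g)$ \emph{short} if $|xg_\infty|\leq C_0$ and $|g_\infty^{-1}y|\leq C_0Q$ respectively, where $C_0$ is large in terms of $\Omega_\infty$. We have $\vol\hat\cX=N_2^{-\lfloor m^2/4\rfloor}$ and $\vol\hat\cY=N_2^{a^2+1-c}$. It follows that short vectors of either kind have normalized length $\lesssim\Delta$.

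Let $T(g)$ be the maximum of $\lambda(\cdot)^{-1}$ over $\cX(g)$, $\cY(g)$ and their duals. Up to constants, all normalized successive minima of these lattices lie between $T(g)^{-1}$ and $T(g)$. Right translation by $\Omega$ changes $T$ by at most a constant factor $C_1\geq1$. Put $T_0=\Delta^{1/(8m)}$. The number of short $x$ is $\lesssim\Delta^mT(g)^{m-1}$, so Corollary \ref{cor:tail} and a dyadic decomposition give
\begin{equation}\label{skew}
\int_{[G_m],\ T(g)>T_0/C_1}|\phi'(g)|^2\,\#\{x\text{ short}\}\,dg\lesssim\Delta^mT_0^{-1}V_{m-1}.
\end{equation}
If $T(g)\leq T_0$, then in reduced bases all short vectors have coordinates at most $B$, for some $B\approx\Delta T_0$. We may assume $\Delta T_0\leq B\leq\Delta^2$, since $c_m$ is small. Note that
\begin{equation}\label{B}
B^{m-1/4}\lesssim\Delta^mT_0^{-1}.
\end{equation}

\subsection{The case of even $m$}

\begin{lemma}\label{lem:SL2}
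In a unitary representation of $\SL_2(\mathbb F_p)$, let $E$ and $E'$ be the projections onto eigenspaces for non-trivial characters of the upper and the lower unipotent subgroup. Then $\|EE'\|\leq p^{-1/5}$ for large $p$.
\end{lemma}

\begin{proof}
We may assume that the representation is irreducible and non-trivial, so of dimension at least $(p-1)/2$. The matrices $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ with $t\neq0$ are distinct. So $EE'E-p^{-1}E$ is the action of a function on the group that is bounded by $p^{-3}$. By Plancherel's formula its Hilbert--Schmidt norm is at most $(2/(p-1))^{1/2}$. Hence $\|EE'\|^2\ll p^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:even}
If $m$ is even, then $M(\cS)\lesssim\Delta^mT_0^{-1}V_{m-1}$.
\end{proposition}

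\begin{proof}
Here $d+1=m-1$, and the local definitions show that $\langle x,y\rangle=xy/N_2$ is a perfect pairing $\cX(g)\times\cY(g)\to\Z$. On short vectors it is $O(Q/N_2)=O(\Delta^2)$.

A coset $\gamma\in R(\Q)\backslash G_m(\Q)$ is determined by its last row $x$ and by the preceding row $w$ modulo $\Q x$. The value $\phi'_\psi(\gamma g)$ is the Fourier coefficient at the character $\psi(wb)$ of the function $b\mapsto\phi'((1+bx)g)$ on $[x^\perp]$. If $\gamma g\in\cS\Omega$, then $x$ is short, and there is a short $y$ with $xy=0$ and $wy=Q$.

For short $x,y$ with $xy=0$, define the operator
\[
E_{x,y}u(g')=\frac1{N_2}\int_{\prod_{p\mid N_2}p^{-1}\Z_p}\psi(-tQ)\,u((1+tyx)g')\,dt.
\]
For fixed $x$ these are commuting projections. The operator $E_{x,y}$ multiplies the $w$-th Fourier coefficient by $0$ or $1$, and by $1$ if $wy=Q$. Let $\mathbf P_x$ be the supremum of the $E_{x,y}$ over all short $y\in x^\perp$. This set of $y$ is unchanged by $g\mapsto(1+bx)g$. Parseval's identity on $[x^\perp]$ now gives
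\[
M(\cS)\leq\int_{[G_m]}\ \sum_{x\text{ short}}|\mathbf P_x\phi'(g)|^2dg.
\]

Let $\mathcal K$ be the stabilizer of $\hat\cY$ in $\prod_{p\mid N_2}G_m(\Q_p)$. The two lattices and their short vectors are constant on $g\mathcal K$. The matrices $1+tyx$ lie in $g\mathcal Kg^{-1}$, and $\phi'$ is fixed by the kernel of reduction modulo $N_2$ in $\mathcal K$. So on the fibre $g\mathcal K$ we are working in the regular representation of $\GL(\cY(g)/N_2\cY(g))$. There $E_{x,y}$ is the projection attached to a primitive character of the group of transvections $y''\mapsto y''+j\langle x,y''\rangle y$, $j\in\Z/N_2\Z$. With $\mathbf S_g=\sum_x\mathbf P_x$ acting in this representation, we get
\[
M(\cS)\leq\int_{[G_m]}\|\mathbf S_g\|\,|\phi'(g)|^2dg.
\]
Trivially $\|\mathbf S_g\|\leq\#\{x\text{ short}\}$. By \eqref{skew}, \eqref{B} and Corollary \ref{cor:tail}, it remains to show that $\|\mathbf S_g\|\ll B^{m-1/4}$ when $T(g)\leq T_0$.

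Consider two pairs $(x,y)$ and $(x',y')$ for which $n=\langle x,y'\rangle\langle x',y\rangle$ is non-zero. Modulo a prime $p\mid N_2$ with $p\nmid n$, the space is the direct sum of the plane spanned by $y,y'$ and of $x^\perp\cap x'^\perp$. The two groups of transvections are opposite unipotent subgroups of $\SL_2$ of this plane. The projections are tensor products over $p\mid N_2$, and $n\ll\Delta^4$. So Lemma \ref{lem:SL2} and \eqref{Delta} give
\begin{equation}\label{orth}
\|E_{x,y}E_{x',y'}\|\ll(\Delta^4/N_2)^{1/5}\leq B^{-4m}.
\end{equation}

Order the short $y\in x^\perp$, and put $E^\circ_{x,y}=E_{x,y}\prod_{y_1<y}(1-E_{x,y_1})$. These are mutually orthogonal projections with sum $\mathbf P_x$. Let $\mathbf A_{x,x'}$ be the sum of those with $x'y=0$. There are $O(B^m)$ short vectors, so \eqref{orth} shows that $(\mathbf P_x-\mathbf A_{x,x'})(\mathbf P_{x'}-\mathbf A_{x',x})$ has norm $O(B^{-2m})$. Thus for a unit vector $u$,
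\[
|(\mathbf P_xu,\mathbf P_{x'}u)|\leq\|\mathbf A_{x,x'}u\|+\|\mathbf A_{x',x}u\|+O(B^{-2m}).
\]
Each $y$ is orthogonal to $O(B^{m-1})$ short vectors $x'$. Hence $\sum_{x'}\|\mathbf A_{x,x'}u\|^2\ll B^{m-1}$, and $\sum_{x'}\|\mathbf A_{x,x'}u\|\ll B^{m-1/2}$ by Cauchy--Schwarz. Summing over $x$ gives $\|\mathbf S_gu\|^2\ll B^{2m-1/2}$, as required.
\end{proof}

\subsection{The case of odd $m$}

Now $m=d+1$. We first count solutions of a bilinear equation.

\begin{lemma}\label{lem:count}
Let $A\in\mathrm M_m(\Q)$, let $Q\neq0$, and let $B$ be large. Let $\mathcal N$ be a set of pairs $(x,y)$ of integer vectors with entries at most $B$ and $xAy=Q$. Suppose that $xAu\neq0$ for each such $x$ and each non-zero integer vector $u$ with entries at most $B^{2m^3}$. Then $O_\varepsilon(B^{m-1+\varepsilon})$ vectors $x$ occur in $\mathcal N$, uniformly in $A$ and $Q$.
\end{lemma}

\begin{proof}
The rational matrices $A'$ for which $xA'y$ is constant on $\mathcal N$ form a vector space containing $A$. It is cut out by integer linear equations with coefficients at most $2B^2$. So it has a basis of integer matrices $A_i$ with entries $O(B^{2m^2-2})$.

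Let $(x,y)\in\mathcal N$. The rows $xA_i$ span $\Q^m$. Otherwise they would annihilate a non-zero integer vector $u$ with entries at most $B^{2m^3}$, and then $xAu=0$. By Cramer's rule $\mathsf D(x)y=\mathsf C(x)$ and $\mathsf D(x)\neq0$, for one of $O(1)$ pairs $(\mathsf D,\mathsf C)$. Here $\mathsf D$ is a form of degree $m$, $\mathsf C$ is a vector of forms of degree $m-1$, and all coefficients are integers of size $B^{O(1)}$. As $y\neq0$, some $\mathsf C_j(x)/\mathsf D(x)$ is a non-zero integer.

Fix $\mathsf D$, $\mathsf C$ and $j$, and choose $x_1\in\{0,\dots,m\}^m$ with $\mathsf D(x_1)\neq0$. The possible $x$ lie on $O(B^{m-1})$ progressions $x_0+tx_1$ with $x_0,t\ll B$. On each of them, $\mathsf C_j/\mathsf D$ is either identically zero or equal to $p_1(t)/p_2(t)$, where $p_1,p_2$ are coprime integer polynomials with coefficients $B^{O(1)}$ and $\deg p_1<\deg p_2$. If this quotient is an integer, then $p_2(t)$ divides the resultant of $p_1$ and $p_2$, a non-zero integer of size $B^{O(1)}$. The divisor bound leaves $O(B^\varepsilon)$ values of $t$.
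\end{proof}

For $g=n(b)h\in P_m(\A)$ consider the lattices
\[
\Lambda_0(h)=\cY(g)\cap\Q^d,\qquad\Lambda_1(h)=\cX(g)^*\cap\Q^d.
\]
They depend only on $h$, and have the same covolumes as $\cY(g)$ and $\cX(g)^*$ respectively. We have $N_2\Lambda_1\subset\Lambda_0\subset\Lambda_1$ and $[\Lambda_1:\Lambda_0]=N_2^a$. At $p\mid N_2$, the joint stabilizer of their local conditions is $J_d$.

Lemma \ref{lem:count} does not apply when $\Lambda_0(h)$ has a very short vector. An Eisenstein series can have large mass in such a cusp. The next lemma shows that the Steinberg components prevent this unless $\Lambda_1(h)$ is also in the cusp.

\begin{lemma}\label{lem:cusp}
Let $0<t_0\leq t_1\ll1$. The integral of $|\phi|^2$ over the set of $h\in[G_d]$ with $|\det h|\asymp Z$, $\lambda(\Lambda_0(h))\leq t_0$ and $\lambda(\Lambda_1(h))\geq t_1$ is $\lesssim(t_0/t_1)V_{d-1}$.
\end{lemma}

\begin{proof}
After applying $h\mapsto{}^th^{-1}$ and translating, we may assume that the lattices consist of rows, that $\hat\Lambda_0=\hat\Z^d$, and that $|\det h|=1$. Call a rational subspace $E$ of dimension $r$ \emph{balanced} if $r$ is even and $[E\cap\Lambda_1:E\cap\Lambda_0]=N_2^{r/2}$. A balanced subspace has the same normalized covolume in both lattices. So on our set, Minkowski's theorem gives a constant $c_0>0$ with
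\begin{equation}\label{long}
\mathrm{covol}(E\cap\Lambda_0(h))\geq(c_0t_1)^{\dim E}\qquad\text{for all balanced }E.
\end{equation}

For $1\leq r\leq d$ let $E_r$ be spanned by $e_{d-r+1},\dots,e_d$. Let $\phi_r$ be the Whittaker coefficient, on the factor $G_r$, of the constant term of $\phi$ along the parabolic of type $(d-r,r)$. This constant term vanishes if $r$ is odd. For even $r$, the group $\GL(E_r)(\Q_p)$ acts on it through representations $\tau_z$, for each $p\mid N_2$. The vector obtained by evaluating at $h$ is fixed by the joint stabilizer of $E_r\cap\Lambda_0(h)$ and $E_r\cap\Lambda_1(h)$, because $\Q_p^d$ has a basis adapted to $E_r$ and to both lattices. This parahoric must have two equal blocks. So $\phi_r(h)=0$ unless $E_r$ is balanced for $h$.

Let $Y_r$ be the unipotent radical of the standard parabolic of type $(d-r+1,1,\dots,1)$, with $Y_{d+1}=Y_d$. Let $\phi^{[r]}$ be the $(Y_r,\psi)$-coefficient of $\phi$. Thus $\phi^{[1]}=\phi$ and $\phi^{[d]}=\phi_d$. For $r<d$, the Fourier expansion of $\phi^{[r]}$ along $Y_{r+1}/Y_r$ has constant term $\phi_r$. Its other terms are the translates of $\phi^{[r+1]}$ by $P_{d-r}(\Q)\backslash G_{d-r}(\Q)$.

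Let $\mathcal E_r$ be the set of $h\in G_d(\A)^1$ with $\|e_dh\|\leq t_0$ such that \eqref{long} holds for all balanced $E\supset E_r$. It is left invariant under $\Gamma_r=\Q^\times G_{d-r}(\Q)Y_{r+1}(\A)$, and $\mathcal E_r\subset\mathcal E_{r+1}$. Unfolding over the short vector bounds our integral by that of $|\phi|^2$ over $\Q^\times P_d(\Q)\backslash\mathcal E_1$. Successive applications of Parseval's identity bound this by
\[
\sum_{r=1}^d\int_{\Gamma_r\backslash\mathcal E_r}|\phi_r|^2.
\]

In the $r$-th term use Iwasawa coordinates, with Levi part $(h_2,h_1)\in G_{d-r}\times G_r$, and put $t=|\det h_1|$. The integrand is supported on $\|e_rh_1\|\leq t_0$ and $t\geq(c_0t_1)^r$. Write $\phi_\bs=E(\mathfrak f_\bs)$. Up to the modular factor, which cancels against the measure, the constant term of $\phi_\bs$ is a sum of $O(1)$ Eisenstein series on $G_{d-r}\times G_r$. They correspond to splittings $(\bs'',\bs')$ of $\bs$. Their sections arise from $\mathfrak f_\bs$ by unitary intertwining operators, and so keep its norm, level and $K$-types \cite{MW}.

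Fix $t$. Apply the Plancherel formula on $[G_{d-r}]^1$ \cite{MW} in the trace zero part of $\bs''$, and Cauchy--Schwarz in the other variables of $\mathcal B$. Then expand in an orthonormal basis of $\Pi_{\bs''}$, apply Lemma \ref{lem:RS} and \eqref{eisnorm} on $G_r$, and integrate over $K_d$. The result is
\[
\lesssim\frac{t_0^r}{t}\sup_\bs\|\mathfrak f_\bs\|^2\lesssim\frac{t_0^r}{t}V_{d-1},
\]
by \eqref{eisnorm} and \eqref{norms}. Integrating against $d^\times t$ over $t\geq(c_0t_1)^r$ gives $\lesssim(t_0/t_1)^rV_{d-1}$.
\end{proof}

Let $\cS_2$ be the set of $g=n(b)h\in\cS$ such that $T(g)\leq T_0$ and $\Lambda_0(h)$ contains a non-zero vector whose normalized length in $\cY(g)$ is at most $B^{2m^3+1}$. Let $\cS_1=\cS\smallsetminus\cS_2$.

\begin{proposition}\label{prop:odd}
If $m$ is odd, then $M(\cS_1)\lesssim\Delta^mT_0^{-1}V_{m-1}$ and $\int_{\cS_2}|F|^2\lesssim\Delta^{-1}V_d/Z$.
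\end{proposition}

\begin{proof}
We have $M(\cS_1)=\int_{[G_m]}|\phi'(g)|^2\,\mathsf n(g)\,dg$, where $\mathsf n(g)$ counts the $\gamma\in P_m(\Q)\backslash G_m(\Q)$ with $\gamma g\in\cS_1\Omega$. Such a coset is determined by its last row $x$. This row is short, and $xy=Q$ for some short $y$. The range $T(g)>T_0/C_1$ is covered by \eqref{skew}. In the remaining range, the definition of $\cS_1$ shows that non-zero vectors of $\cY(g)\cap x^\perp$ have normalized length $\gg B^{2m^3+1}$. A vector with coordinates at most $B^{2m^3}$ in a reduced basis has normalized length $\ll B^{2m^3}T_0$, which is smaller. So Lemma \ref{lem:count} gives $\mathsf n(g)\lesssim B^{m-1}$. The first claim follows from \eqref{B} and Corollary \ref{cor:tail}.

On $\cS_2$, the sum over $\ell$ in Lemma \ref{lem:poisson} has $O(B^m)$ non-zero terms. Apply Cauchy--Schwarz to it, unfold the integral over $b$, and use Plancherel's formula on $\A^d$. The functions $\Phi(\cdot\,k)$, $k\in\mathcal R$, have disjoint supports, and $|\mathcal R|\,\|\Phi\|_2^2\ll N_2^{-a^2}$. Also, $\mathcal R$ preserves both lattices $\Lambda_i$. Hence
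\[
\int_{\cS_2}|F|^2\ll B^mZ^{-1}N_2^{-a^2}\int_{\mathcal D}|\phi|^2,
\]
where $\mathcal D$ is the image of $\cS_2$ in $[G_d]$.

To pass from normalized lengths in $\cY(g)$ or $\cX(g)^*$ to those in $\Lambda_0$ or $\Lambda_1$, one multiplies by the covolume raised to the power $-1/(md)$. The covolume of $\Lambda_1$ is $\approx\Delta^m$, and that of $\Lambda_0$ is $N_2^a$ times as large. So $\mathcal D$ lies in a set as in Lemma \ref{lem:cusp} with $t_0/t_1\ll B^{2m^3+1}T_0N_2^{-1/(2m)}$. Together with \eqref{volumes} this gives
\[
\int_{\cS_2}|F|^2\lesssim B^{2m^3+m+2}N_2^{-1/(2m)}V_d/Z.
\]
The second claim follows from $B\leq\Delta^2$ and \eqref{Delta}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

For even $m$ put $\cS_1=\cS$ and $\cS_2=\emptyset$. In both cases, \eqref{thicken}, \eqref{constant} and Propositions \ref{prop:even} and \ref{prop:odd} give $\int_{\cS_1}|\varphi|^2\lesssim V_d/T_0$. For odd $m$, counting all short $x$ and using Corollary \ref{cor:tail} gives $M(\cS)\lesssim\Delta^mV_{m-1}$, and so $\int_{\cS}|\varphi|^2\lesssim V_d$. By Cauchy--Schwarz and \eqref{Fnorm},
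\[
|\cP_Z|^2\ll\|F\|^2\int_{\cS_1}|\varphi|^2+\int_{\cS_2}|F|^2\int_{\cS}|\varphi|^2\lesssim\big(T_0^{-1}+\Delta^{-1}\big)\frac{V_d^2}{Z}.
\]
This is Proposition \ref{prop:upper}, and the proof of Theorem \ref{thm:main} is complete. \qed

\section{Application to smooth levels}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:intro} and Corollary \ref{cor:intro}]
Put $\eta=m^{-8}$. Multiply prime factors of $N$ together until the product $D$ first reaches $N^{\theta+\eta}$. Then $D\leq N^{\theta+2\eta}\leq N^{\theta+m^{-7}}$, so Theorem \ref{thm:main} applies with $\delta=c_mm^{-8}$. The corollary follows because $\mathrm{Sym}^j\tau$ is a cuspidal automorphic representation of $\GL_{j+1}(\A)$, by Newton and Thorne \cite{NT}.
\end{proof}

We end with two comments.
\begin{itemize}
\item[i)] Theorem \ref{thm:main} also covers levels with only two prime factors. For $m=4$ it applies to $N=p_1p_2$ with $p_1$ slightly larger than $N^{1/2}$ on the logarithmic scale.
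\item[ii)] Both factors are needed for this argument. Without $N_1$ we have $\Delta<1$, and there are no sheets to compare. Without $N_2$ we have nothing that makes the sheets orthogonal. This is why prime levels are not covered.
\end{itemize}

\end{document}
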